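\documentclass[12pt,twoside]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\Spec}{\operatorname{Spec}}
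\newcommand{\pt}{\operatorname{pt}}

\title{Shokurov's smoothness conjecture for isolated quasi-homogeneous singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an isolated $\Q$-Gorenstein quasi-homogeneous singularity of dimension $n$ has minimal log discrepancy at most $n-1$ unless it is a smooth point. This is Shokurov's smoothness conjecture for these singularities. The same holds for every singularity that has an orbifold resolution with a single smooth antiample exceptional divisor. We assemble the iterated fibers of the Seifert link into a graded ring, and show that a large discrepancy forces this ring to have rank one in each integer degree. The ranks determine the isotropy of the link, and through it the Hilbert series of the singularity.
\end{abstract}

\tableofcontents

\section{Introduction}

A quasi-homogeneous singularity is the vertex $o$ of $X=\Spec A$, where $A=\bigoplus_{r\geq0}A_r$ is a finitely generated normal graded domain with $A_0=\C$. The simple surface singularities are the first examples. The grading defines a $\C^*$-action. When $X\setminus\{o\}$ is smooth, the unit circle makes the link of $o$ a Seifert fibration over an orbifold.

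The minimal log discrepancy $\mld_o(X)$ is the basic numerical invariant of a singularity in birational geometry, and it is larger for milder singularities. Table \ref{table: examples} lists some values. Shokurov \cite{Sh} conjectured that every normal $\Q$-Gorenstein singularity of dimension $n$ satisfies $\mld_o(X)\leq n$, with equality only at a smooth point. In its stronger form, the conjecture says that $\mld_o(X)>n-1$ already forces smoothness.

\begin{table}[h!]
\centering
\begin{tabular}{||c|c|c||}
\hline
Singularity & Dimension & $\mld_o(X)$\\
\hline\hline
smooth point & $n$ & $n$\\
\hline
$z_0^k+\dots+z_n^k=0$, \ $2\leq k\leq n$ & $n$ & $n+1-k$\\
\hline
$\C^n/\mu_k$, scalar action & $n$ & $n/k$\\
\hline
simple singularity $\C^2/G$ & $2$ & $1$\\
\hline
\end{tabular}
\caption{Minimal log discrepancies of some quasi-homogeneous singularities.}
\label{table: examples}
\end{table}

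We prove the stronger form for isolated quasi-homogeneous singularities in every dimension. A related result is the contact McKay correspondence of Digiosia and Nelson \cite{DN}. For the link of a simple singularity, they show that the iterated Seifert fibers give generators of even degree, so that nothing cancels and the ranks of contact homology record the isotropy of the base. Our argument runs in the opposite direction: we determine the ranks first, and then recover the isotropy and the singularity from them.

\subsection{Definitions and overview of minimal log discrepancies}

Let $X$ be a normal complex variety of dimension $n\geq2$ with $K_X$ $\Q$-Cartier, and let $o\in X$ be a closed point. If $p:X'\to X$ is birational, with $X'$ normal, the \emph{log discrepancy} $a(F)$ of a prime divisor $F\subset X'$ is one plus its coefficient in $K_{X'}-p^*K_X$. The \emph{minimal log discrepancy} $\mld_o(X)$ is the infimum of $a(F)$ over all such $F$ with $p(F)=\{o\}$.

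By an \emph{orbifold} we mean a smooth, separated, connected Deligne--Mumford stack of finite type with trivial generic stabilizer. We write $|B|$ for the coarse space of an orbifold $B$. A variety $Z$ with quotient singularities is the coarse space of a canonical orbifold $\cZ$, whose stabilizers are trivial in codimension one \cite[Prop.~2.8]{Vi}.

\begin{definition}\label{def: Seifert}
The singularity $o\in X$ is of \emph{Seifert type} if there is a projective birational morphism $\pi:Z\to X$, which is an isomorphism over $X\setminus\{o\}$, such that
\begin{itemize}
\itemsep-.2em
\item $Z$ has quotient singularities;
\item the reduced preimage $B$ of $o$ in the canonical orbifold $\cZ$ is a smooth divisor;
\item $-B$ is $\pi$-ample.
\end{itemize}
\end{definition}

No group action on $X$ is required, and the singularity need not be isolated.

\subsection{Main result and connections to other work}

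\begin{theorem}\label{theorem: main}
Let $o\in X$ be a normal $\Q$-Gorenstein singularity of Seifert type and of dimension $n\geq2$. If $\mld_o(X)>n-1$, then $X$ is smooth at $o$. In particular $\mld_o(X)\leq n$, with equality if and only if $o$ is a smooth point.
\end{theorem}

The weighted blow-up of the vertex satisfies Definition \ref{def: Seifert} in the following situation, by Lemma \ref{lemma: cones}.

\begin{corollary}\label{corollary: cones}
Let $o\in X$ be a $\Q$-Gorenstein quasi-homogeneous singularity of dimension $n\geq 2$. Suppose that $X\setminus\{o\}$ is smooth, or more generally has quotient singularities. Then either $X$ is smooth, or $\mld_o(X)\leq n-1$.
\end{corollary}

The quadric cone shows that the bound $n-1$ is sharp.

\begin{remark}
The closest earlier result is due to Li and Zhou \cite{LZ2}. They proved the inequality $\mld_o(X)\leq n$ for isolated Fano cone singularities, that is, isolated log terminal quasi-homogeneous singularities, by bend and break for orbifold curves. They left the case of equality open, and observed that it would follow from a conjectural characterization of weighted projective spaces by orbifold rational curves. Corollary \ref{corollary: cones} settles the case of equality and gives the gap between $n-1$ and $n$. We do not prove their conjectural characterization.

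Other known cases of Shokurov's conjecture include threefolds (see \cite{Ma,Am}), toric varieties \cite{Am}, local complete intersections \cite{EM}, and classes of quotients of these \cite{NS}. Theorem \ref{theorem: main} makes no assumption on the equations of $X$. It does not address singularities that are not of Seifert type.
\end{remark}

\begin{remark}
In \cite{LZ1}, Li and Zhou consider asymptotically conical Ricci-flat K\"ahler metrics on $\C^n$ whose cone at infinity has a smooth link. They show that this cone is an isolated Fano cone singularity of minimal log discrepancy $n$. For $n=3$ they conclude that the metric is flat, using the known case of Shokurov's conjecture. Corollary \ref{corollary: cones} supplies that input in every dimension.
\end{remark}

\subsection{Structure of proof of main theorem}

Assume $\mld_o(X)>n-1$, and let $L=\cO_{\cZ}(-B)|_B$. Section \ref{section: setup} attaches a number $\ell(Q,T)$ to each twisted sector $Q$ of $B$ and each of its periods $T$. When $T>0$, this number is a positive integer multiple of a log discrepancy, and so it exceeds $n-1$.

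In Section \ref{section: quantum} we form a graded ring $\cA$ from the orbifold quantum cohomology of $B$. The bound on $\ell$ makes $\cA$ one dimensional in degree zero. Bend and break then gives a positive Gromov--Witten invariant, which shows that $c_1(L)$ is invertible in $\cA$. Hence $\cA$ has rank one in each integer degree. Proposition \ref{proposition: ranks} converts this into exact formulas for the dimensions and ages of the sectors.

Section \ref{section: section ring} studies $R=\bigoplus_{r\geq0}H^0(B,L^r)$. As in the theorem of Kobayashi and Ochiai \cite{KO}, Riemann--Roch and Kodaira vanishing give
\[
\sum_{r\geq0}\dim R_r\,t^r=\frac1{D(t)},
\]
where $D$ is now a product of cyclotomic polynomials determined by the isotropy of $B$. The curves of Section \ref{section: quantum} embed each $R_r$ in the degree $r$ part of a polynomial ring, whose weights $b_j$ come from a point with the largest stabilizer. Finally, an independence statement in the spirit of Franz's lemma \cite{Fr} shows that $D(t)=\prod_j(1-t^{b_j})$. Thus $R$ is a polynomial ring, and it follows that $X$ is smooth at $o$.

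\subsection{Connections to cylindrical contact homology}

McLean \cite{Mc} showed that the minimal discrepancy of an isolated singularity can be read from the Conley--Zehnder indices of Reeb orbits on its link. For an isolated quasi-homogeneous singularity, the Seifert circle action is a Reeb flow. A pair $(Q,T)$ with $T>0$ is then a Morse--Bott family of orbits of period $T$, and its lowest generator has degree $2\ell(Q,T)-2$ in contact homology; see \cite{LZ1}. Our hypothesis is therefore a form of dynamical convexity.

For a simple singularity $\C^2/G$, the part of $\cA$ with $T>0$ is the graded vector space computed in \cite{DN}. It has rank $|\mathrm{Conj}(G)|-1$ in the lowest degree and rank $|\mathrm{Conj}(G)|$ afterwards. In the McKay correspondence of McLean and Ritter \cite{MR}, such constant ranks come from the vanishing of symplectic cohomology. The invertibility of $c_1(L)$ plays that role here. This dictionary parallels the proof, which is algebraic and uses no Floer theory.

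\section{Geometric setup and sectors}\label{section: setup}

We first check that cones are of Seifert type. We then relate the sectors of $B$ to log discrepancies, and collect the facts about orbifold curves that we use.

\subsection{The exceptional orbifold}

\begin{lemma}\label{lemma: cones}
If $o\in X$ is quasi-homogeneous and $X\setminus\{o\}$ has quotient singularities, then $o$ is of Seifert type.
\end{lemma}

\begin{proof}
After rescaling the grading, the $\C^*$-action is effective. It lifts to the canonical orbifold $\cU$ of $X\setminus\{o\}$. Let $\cZ=[(\cU\times\C)/\C^*]$, where $\C^*$ acts on $\C$ with weight $-1$. The coarse space of $\cZ$ is the weighted blow-up of $o$. The zero section $B=[\cU/\C^*]$ is a smooth divisor with antiample normal bundle, and its complement is $\cU$. Since the action is effective, $B$ has trivial generic stabilizer. Thus $\cZ$ has trivial stabilizers in codimension one, and is the canonical orbifold of its coarse space.
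\end{proof}

\begin{notation}\label{notation: standing}
From now on, $o\in X$ is as in Theorem \ref{theorem: main}, and
\[
\mld_o(X)>n-1 .
\]
We also write $\pi$ for the map $\cZ\to X$. The divisor $B$ is connected by Zariski's main theorem. It is an orbifold of dimension $n-1$ with projective coarse space. We set
\[
L:=\cO_{\cZ}(-B)|_B,\qquad x:=c_1(L),\qquad d:=a(|B|)>0 .
\]
The line bundle $L$ is ample. Since $K_{\cZ}=\pi^*K_X+(d-1)B$, adjunction gives $K_B\sim_{\Q}-dL$.
\end{notation}

\subsection{Sectors and log discrepancies}

A \emph{sector} is a connected component $Q$ of the inertia stack of $B$. Its points are pairs $(y,g)$, where $g$ lies in the stabilizer of $y\in B$. The untwisted sector, with $g=1$, is $B$ itself. Write the eigenvalues of $g$ on $T_yB$ as $e^{2\pi i\theta_j}$ with $0\leq\theta_j<1$, and set
\[
\age(Q):=\sum_j\theta_j,\qquad c(Q):=\#\{j\mid\theta_j\neq0\},\qquad e(Q):=n-c(Q)=\dim Q+1 .
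\]
A twisted sector has positive age. Replacing $g$ by $g^{-1}$ gives a sector $\overline Q$, and $\age(Q)+\age(\overline Q)=c(Q)$.

\begin{definition}
A real number $T$ is a \emph{period} of $Q$ if $g$ acts on $L_y^{-1}$ by $e^{2\pi iT}$. For such a $T$ we define
\[
\ell(Q,T):=dT+\age(Q).
\]
\end{definition}

If $T$ is a period of $Q$, then $-T$ is a period of $\overline Q$, and
\begin{equation}\label{equation: duality}
\ell(Q,T)+\ell(\overline Q,-T)=n-e(Q).
\end{equation}
The next lemma is a form of the Reid--Tai computation; for isolated cones see \cite{LZ1}.

\begin{lemma}\label{lemma: discrepancy}
If $T>0$ is a period of $Q$, then $\ell(Q,T)>n-1$.
\end{lemma}

\begin{proof}
Take $(y,g)\in Q$ and an \'etale chart of $\cZ$ at $y$ on which $g$ acts. Choose local coordinates $w,z_1,\dots,z_{n-1}$ with $B=\{w=0\}$, such that $g$ multiplies $w$ by $e^{2\pi iT}$ and $z_j$ by $e^{2\pi i\theta_j}$. This is possible because $L^{-1}$ is the normal bundle of $B$.

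Let $v$ be the monomial valuation with weights $T,\theta_1,\dots,\theta_{n-1}$. Every $g$-invariant monomial has integer weight. Hence the restriction of $v$ to $\C(X)$ is $k\cdot\operatorname{ord}_F$ for a prime divisor $F$ over $X$ and an integer $k\geq1$. The center of $F$ is $o$, because $T>0$. On the chart, $\pi^*K_X=K_{\cZ}+(1-d)B$. By the behavior of log discrepancies under finite covers \cite[Prop.~5.20]{KM},
\[
k\,a(F)=T+\sum_j\theta_j+(d-1)T=\ell(Q,T).
\]
Since $a(F)>n-1$, the lemma follows.
\end{proof}

\subsection{Twisted stable maps}\label{subsection: twisted}

We use the theory of Abramovich and Vistoli \cite{AV} and of Abramovich, Graber, and Vistoli \cite{AGV}; see also \cite{CR}. A twisted stable map is a representable morphism to $B$ from a nodal curve with cyclic stabilizers at its nodes and markings, whose coarse map is stable. Its \emph{degree} is the degree of the pullback of $L$. A marking of order $r$, with local coordinate $\zeta$, \emph{lies in} the sector of $(y,g)$ if the rotation $\zeta\mapsto e^{2\pi i/r}\zeta$ is sent to $g$. We need the following facts.

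\begin{enumerate}[(T1)]
\item Twisted stable maps of fixed genus, degree, and number of markings form a proper stack, which is finite over the corresponding stack of stable maps to $|B|$. Adding an untwisted marking gives the universal curve.

\item Consider genus zero maps of degree $T$ with markings in $Q_1,\dots,Q_k$. If there is such a map, and $T_i$ is a period of $Q_i$, then $T+\sum T_i\in\Z$. The virtual dimension is the integer
\[
dT+n-4+k-\sum_i\age(Q_i).
\]
Every component has at least this dimension. If all components have exactly this dimension, the virtual class is the fundamental class.

\item Let $H=\bigoplus_QH^{\mathrm{ev}}(Q;\C)$, with the Poincar\'e pairing between $Q$ and $\overline Q$. The three-point genus zero invariants define a commutative, associative, unital product by
\[
(\alpha*\beta,\gamma)=\sum_{T\geq0}\langle\alpha,\beta,\gamma\rangle_T\,q^T ,
\]
where $\langle\ \cdot\ \rangle_T$ is the sum over all curve classes of degree $T$. The product is graded when $H^{2j}(Q)$ has degree $j+\age(Q)$ and $q$ has degree $d$. The $q^0$ term of $x*\alpha$ is the cup product of $\alpha$ with the restriction of $x$. For $T>0$, the divisor equation gives $\langle x,\alpha,\beta\rangle_T=T\langle\alpha,\beta\rangle_T$.
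\end{enumerate}

Statement (T1) also holds over a noetherian base on which the orders of the stabilizers are invertible, and the dimension estimate in (T2) holds over each geometric point of such a base. The different normalizations of the invariants in the literature differ by positive factors, which will not matter.

\section{Filtered quantum cohomology}\label{section: quantum}

In this section we find a positive Gromov--Witten invariant of $B$, and use it to compute the ranks of its quantum cohomology. Lemmas \ref{lemma: bend} and \ref{lemma: existence} are versions of Mori's argument \cite{Mo}, which was carried over to orbifolds in \cite{CT,LZ2}. We give proofs of the precise statements that we need.

\subsection{Teardrops of least degree}

A \emph{teardrop} in $B$ is a nonconstant twisted stable map of genus zero with irreducible domain and one marking, which is allowed to be untwisted. Degrees have bounded denominators, so if there is a teardrop, then there is one of least degree. Let $\cK_1(T)$ be the stack of genus zero, one-pointed twisted stable maps of degree $T$. Let $\cK_2(T)$ be its universal curve, whose second marking is untwisted.

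The following lemma holds over $\C$, and also for a good reduction of $B$ to an algebraically closed field whose characteristic is prime to the orders of the stabilizers.

\begin{lemma}\label{lemma: bend}
Suppose that $B$ contains a teardrop, and let $T$ be the least degree of a teardrop. Then:
\begin{enumerate}[\em (a)]
\itemsep-.2em
\item every point of $\cK_1(T)$ is a teardrop;
\item the evaluation map $\cK_2(T)\to|B|\times|B|$ has finite fibers away from the diagonal;
\item the fibers of the evaluation map $\cK_1(T)\to|B|$ have dimension at most $n-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The dual tree of a reducible domain has at least two leaves. Each leaf has at most two special points, so it is not contracted. One of the leaves does not contain the marking. With its node as the marking, this leaf is a teardrop of degree less than $T$, which is impossible. This proves (a).

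To prove (b), fix distinct points $y,p\in|B|$. By (a), every map in the fiber over $(y,p)$ has irreducible domain. Embed $|B|$ in a projective space so that $p=[1:0:\dots:0]$ and $y=[0:1:0:\dots:0]$. Place the first marking at $t=\infty$ and the second at $t=0$. The coarse map is given by polynomials $F_0(t),F_1(t),\dots$ of degree at most some fixed $\delta$. After rescaling the $F_i$ and the coordinate $t$, we may assume that $F_0(0)=1$ and that $F_1$ is monic of degree $\delta$. The remaining freedom is the action of $\mu_\delta$ on $t$. Thus the coarse maps are parametrized by a quasi-affine variety. By (T1), our fiber is proper and is finite over this variety. Hence it is finite.

To prove (c), take a component of the fiber over $y$. The universal curve over it has one more dimension, and maps generically finitely to $|B|$ by (b).
\end{proof}

\begin{lemma}\label{lemma: existence}
The orbifold $B$ contains a teardrop.
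\end{lemma}

\begin{proof}
Choose a curve in $|B|$ that meets the locus with trivial stabilizers. After a sufficiently ramified cover it lifts to $B$. This gives a nonconstant morphism $f:C\to B$ from a smooth projective curve of genus $\gamma>0$. Spread out $B$, $L$, $f$, and the relation $K_B\sim_\Q-dL$ over a finitely generated subring $\Lambda\subset\C$. We may assume that $B$ is smooth and proper over $\Lambda$, with projective coarse space, and that the orders of its stabilizers are invertible in $\Lambda$.

Work over the algebraic closure of the residue field at a closed point of $\Spec\Lambda$. After composing $f$ with a power of Frobenius, we have $-K_B\cdot C>(n-1)\gamma$. Choose $z\in C$ such that $f(z)$ has trivial stabilizer. The deformations of $f$ that fix $f(z)$ have dimension at least
\[
\chi\big(C,f^*T_B(-z)\big)=-K_B\cdot C-(n-1)\gamma>0 .
\]
Take a nonconstant one-parameter family of them, and regard the graphs as stable maps to $C\times B$ with an untwisted marking at $z$. By (T1), after a finite base change the family extends over a complete curve $S$.

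If all of the domains were irreducible, we would get a morphism $C\times S\to|B|$ contracting $\{z\}\times S$. By the rigidity lemma, the family would then be constant. So some domain consists of $C$ together with a nonempty collection of trees of rational curves. A component at the end of such a tree has one node, which is its only point with a possibly nontrivial stabilizer. It is contracted in $C$, and so by stability it is not contracted in $B$. It is therefore a teardrop.

Let $T$ be the least degree of a teardrop over this field. Lemma \ref{lemma: bend}(c) gives $\dim\cK_1(T)\leq2n-3$. Since ages are at most $n-1$, (T2) gives $\dim\cK_1(T)\geq dT-2$. Thus $dT\leq2n-1$, independently of the closed point.

The union of the stacks $\cK_1(T)$ with $0<dT\leq2n-1$ has finite type over $\Lambda$, and its fiber over each closed point is nonempty. Hence its generic fiber is nonempty. This gives a nonconstant one-pointed stable map over $\C$. It is either a teardrop or has a teardrop as a leaf.
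\end{proof}

We now work over $\C$. Let $T_*$ be the least degree of a teardrop, and choose a sector $Q_*$ such that some teardrop of degree $T_*$ has its marking in $\overline Q_*$. By (T2), $T_*$ is a period of $Q_*$. We write $\pt_Q$ for the class of a point in a sector $Q$.

\begin{proposition}\label{proposition: positive}
We have $\ell(Q_*,T_*)=n$ and
\[
\big\langle\pt_{\overline Q_*},\pt_B\big\rangle_{T_*}>0 .
\]
Moreover, for each point of $\overline Q_*$, the teardrops of degree $T_*$ whose marking lies at that point cover $|B|$.
\end{proposition}

\begin{proof}
Let $\cK_1\subset\cK_1(T_*)$ be the open and closed substack on which the marking lies in $\overline Q_*$, and let $\cK_2$ be its universal curve. Write $\ell=\ell(Q_*,T_*)$ and $e=e(Q_*)$. By (T2), the virtual dimension of $\cK_1$ is
\[
dT_*+n-3-\age(\overline Q_*)=\ell+e-3 .
\]
In particular $\ell$ is an integer, so $\ell\geq n$ by Lemma \ref{lemma: discrepancy}. On the other hand, Lemma \ref{lemma: bend}(c) gives
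\[
\dim\cK_1\leq(n-2)+\dim\overline Q_*=n+e-3 .
\]
Therefore $\ell=n$, and every component of $\cK_1$ has the virtual dimension.

The same is then true of $\cK_2$, whose virtual class is consequently its fundamental class. The evaluation map
\[
\cK_2\to|\overline Q_*|\times|B|
\]
is proper, and its source and target both have dimension $n+e-2$. It is generically finite on each component by Lemma \ref{lemma: bend}(b). Hence it is surjective and has positive degree. This proves the remaining two claims.
\end{proof}

\subsection{The ring of periods}

Define
\[
\cA:=\bigoplus_{(Q,T)}H^{\mathrm{ev}}(Q;\C)\,q^T ,
\]
where the sum is over all sectors $Q$ and all periods $T$ of $Q$, of either sign. By the congruence in (T2), $\cA$ is closed under the quantum product. It is a graded ring, and we write $\cA^k$ for its part of degree $k\in\Q$. The summand indexed by $(Q,T)$ contains the nonzero classes $q^T,xq^T,\dots,x^{e(Q)-1}q^T$, and it occupies exactly the degrees
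\begin{equation}\label{equation: degrees}
\ell(Q,T),\quad\ell(Q,T)+1,\quad\dots,\quad\ell(Q,T)+e(Q)-1 .
\end{equation}
Lemma \ref{lemma: discrepancy} and \eqref{equation: duality} give the ranges in Table \ref{table: degrees}. Since twisted sectors have positive age, it follows that $\cA^0=\C\cdot1$.

\begin{table}[h!]
\centering
\begin{tabular}{||c||c|c|c||}
\hline
Period & $T<0$ & $T=0$ & $T>0$\\
\hline
Degrees $k$ & $k<0$ & $0\leq k\leq n-1$ & $k>n-1$\\
\hline
\end{tabular}
\caption{Degrees of the summands of $\cA$.}
\label{table: degrees}
\end{table}

\begin{lemma}\label{lemma: invertible}
The class $x\in\cA^1$ is invertible.
\end{lemma}

\begin{proof}
Let $\eta=\pt_{\overline Q_*}q^{-T_*}$. By \eqref{equation: duality}, its degree is $n-1-\ell(Q_*,T_*)=-1$. Thus $x*\eta\in\cA^0$ is a multiple of $1$. Pairing with $\pt_B$ and using the divisor equation, we find that this multiple is $T_*\langle\pt_{\overline Q_*},\pt_B\rangle_{T_*}$. It is nonzero by Proposition \ref{proposition: positive}.
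\end{proof}

For weighted projective spaces, the structure described next is visible in the computation of quantum cohomology in \cite{CCLT}.

\begin{proposition}\label{proposition: ranks}
The following hold.
\begin{enumerate}[\em (a)]
\itemsep-.2em
\item The stabilizer of each $y\in B$ acts faithfully on $L_y$, and so is cyclic.
\item Each real number $T$ is a period of at most one sector.
\item If $T$ is a period of $Q$, write $e(T)=e(Q)$ and $\ell(T)=\ell(Q,T)$. Otherwise set $e(T)=0$. Then every period $T>0$ satisfies
\begin{equation}\label{equation: counting}
\ell(T)=n+\sum_{0<T'<T}e(T').
\end{equation}
\item We have $d=\sum_{0<T\leq1}e(T)$. If $m$ is the largest order of a stabilizer, then $T_*=1/m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $g\neq1$ acts trivially on $L_y$, and let $Q$ be the sector of $(y,g)$. Then $0$ is a period of $Q$, and the fixed locus of $g$ in a chart of $\cZ$ has codimension $c(Q)$. Since $\cZ$ has trivial stabilizers in codimension one, $c(Q)\geq2$.

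By Lemma \ref{lemma: invertible}, $x*\pt_Q\neq0$. Its $q^0$ term is a cup product that vanishes for dimension reasons. So it involves only positive periods, and its degree $\age(Q)+n-c(Q)$ exceeds $n-1$. This says that $\age(Q)>c(Q)-1$. The same holds for $\overline Q$, and adding the two inequalities gives $c(Q)>2c(Q)-2$. This contradicts $c(Q)\geq2$, and proves (a).

By (a), the only sector with period $0$ is $B$. Table \ref{table: degrees} now shows that $\cA^k=0$ for $0<k<1$. Multiplication by $x$ is an isomorphism $\cA^k\to\cA^{k+1}$, so
\[
\dim\cA^k=\begin{cases}1&k\in\Z,\\0&\text{otherwise.}\end{cases}
\]
For $k\in\Z$, the line $\cA^k$ therefore lies in a single summand, say the one indexed by $(Q_k,T_k)$. Multiplication by $x$ does not decrease the exponent of $q$, and its $q^0$ term preserves sectors. Hence $T_{k+1}\geq T_k$, and $T_{k+1}=T_k$ implies $Q_{k+1}=Q_k$. This proves (b).

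It also shows that the intervals \eqref{equation: degrees} partition $\Z$, in increasing order of $T$. The interval for $T=0$ is $\{0,\dots,n-1\}$, which gives (c).

For (d), take $T=1$ in \eqref{equation: counting}, and use $\ell(1)=d$ and $e(1)=n$. Finally, the least positive period is $1/m$ by (a). By (c), it is the only positive period with $\ell=n$. Thus $T_*=1/m$ by Proposition \ref{proposition: positive}.
\end{proof}

\section{The section ring of the exceptional orbifold}\label{section: section ring}

We now complete the proof by establishing the following theorem.

\begin{theorem}\label{theorem: polynomial}
The ring $R=\bigoplus_{r\geq0}H^0(B,L^r)$ is a polynomial ring on $n$ homogeneous generators.
\end{theorem}

We will need the following arithmetic statement, whose proof is postponed to Section \ref{subsection: characters}.

\begin{proposition}\label{proposition: arithmetic}
Let $\nu_1,\dots,\nu_m$ be integers, and let $u(t)=\prod_{k=1}^m(1-t^k)^{\nu_k}$. Suppose that
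\begin{enumerate}[\em (i)]
\itemsep-.2em
\item $\sum_{k:\,g^k=1}\nu_k=0$ for each $g\in\mu_m$, so that $u(g)$ is finite and nonzero;
\item $\sum_k\nu_k\lceil hk/m\rceil=0$ for each integer $h\geq1$;
\item for $g\in\mu_m$, the number $|u(g)|$ depends only on the order of $g$.
\end{enumerate}
Then every $\nu_k$ is zero.
\end{proposition}

\begin{notation}\label{notation: weights}
By Proposition \ref{proposition: ranks}(a), we may identify each stabilizer with a subgroup of $\C^*$, through its action on $L^{-1}$. If $g=e^{2\pi iT}$, we write $e(g)=e(T)$, and $Q_g$ denotes the sector with period $T$, if there is one. It is the closed substack of $B$ where the stabilizer contains $g$. In particular, this substack and the number $e(g)$ depend only on the order of $g$.

Fix $y\in Q_*$. Its stabilizer is $\mu_m$. Choose coordinates $z_1,\dots,z_{n-1}$ on an orbifold chart centered at $y$, and a fiber coordinate $w$ on $L^{-1}$, such that $g\in\mu_m$ acts by
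\[
w\mapsto gw,\qquad z_j\mapsto g^{-b_j}z_j,\qquad1\leq b_j\leq m .
\]
We also set $b_0:=m$.
\end{notation}

Computing the sectors at $y$, we find $\ell(h/m)=dh/m+\sum_{j\geq1}\{-hb_j/m\}$, where braces denote the fractional part. For $h=1$ the left side is $n$, which gives $d=\sum_{j=0}^{n-1}b_j$. Thus, for $h\geq1$ and $g\in\mu_m$,
\begin{equation}\label{equation: local}
\ell(h/m)=\sum_{j=0}^{n-1}\Big\lceil\frac{hb_j}m\Big\rceil,\qquad e(g)=\#\{0\leq j\leq n-1\mid g^{b_j}=1\}.
\end{equation}

\subsection{Expanding sections at a point of largest isotropy}

Let $s=w^m$ and $Z_j=w^{b_j}z_j$. We grade the polynomial ring $P=\C[s,Z_1,\dots,Z_{n-1}]$ by giving its generators the degrees $b_0,b_1,\dots,b_{n-1}$.

Near $y$, a section $f\in R_r$ is a $\mu_m$-invariant function $w^rF(z)$. Write $F=\sum_\alpha c_\alpha z^\alpha$ and $b\cdot\alpha=\sum_{j\geq1}b_j\alpha_j$. Only exponents with $b\cdot\alpha\equiv r\pmod m$ occur, and so
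\begin{equation}\label{equation: expansion}
f=\sum_\alpha c_\alpha Z^\alpha s^{(r-b\cdot\alpha)/m}\ \in\ \C[Z_1,\dots,Z_{n-1}]((s^{-1})).
\end{equation}
Let $\tau(f)\in P_r$ be the sum of the terms in which the exponent of $s$ is nonnegative. The next proof uses the standard method of bounding multiplicities by a covering family of curves; cf.\ \cite[Ch.~V]{Ko}.

\begin{lemma}\label{lemma: injective}
The linear map $\tau:R_r\to P_r$ is injective.
\end{lemma}

\begin{proof}
Suppose that $\tau(f)=0$, so that $b\cdot\alpha>r$ whenever $c_\alpha\neq0$. Consider a teardrop of degree $T_*=1/m$ whose marking lies at $(y,e^{-2\pi i/m})\in\overline Q_*$. The marking has order $m$. In a local coordinate $\zeta$ there, the map satisfies
\[
z_j(0)=0,\qquad z_j(e^{2\pi i/m}\zeta)=e^{2\pi ib_j/m}z_j(\zeta).
\]
Since $1\leq b_j\leq m$, the function $z_j(\zeta)$ vanishes to order at least $b_j$. Hence $F(z(\zeta))$ vanishes to order greater than $r$. This zero contributes more than $r/m$ to the degree of the pullback of $L^r$, which equals $r/m$. So $f$ vanishes on the teardrop. These teardrops cover $|B|$ by Proposition \ref{proposition: positive}, and therefore $f=0$.
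\end{proof}

\subsection{The Hilbert series}

Define
\[
D(t):=\prod_g(1-t/g)^{e(g)},
\]
where the product is over all roots of unity. By Proposition \ref{proposition: ranks}(d), $D$ is a polynomial of degree $d$.

\begin{lemma}\label{lemma: Hilbert}
We have $\sum_{r\geq0}\dim R_r\,t^r=1/D(t)$. Moreover, for $g\in\mu_m$,
\begin{equation}\label{equation: leading}
\lim_{t\to g}\frac{(1-t/g)^{e(g)}}{D(t)}=\frac{v(g)}{\prod_{j:\,g^{b_j}\neq1}(1-g^{b_j})},\qquad v(g):=\int_{Q_g}x^{e(g)-1}>0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(r)=\chi(B,L^r)$ for $r\in\Z$. Kawasaki's Riemann--Roch theorem \cite{Ka} gives
\[
\chi(r)=\sum_g\int_{Q_g}\frac{g^{-r}e^{rx}\,\mathrm{Td}(Q_g)}{\prod_i(1-\lambda_i^{-1}e^{-\xi_i})}.
\]
Here the $\xi_i$ are the Chern roots of the normal bundle of $Q_g$, and the $\lambda_i$ are the corresponding eigenvalues of $g$. Thus
\begin{equation}\label{equation: quasi}
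\chi(r)=\sum_gg^{-r}p_g(r),
\end{equation}
where $p_g$ is a polynomial with leading term
\[
\frac{v(g)}{\prod_i(1-\lambda_i^{-1})}\cdot\frac{r^{e(g)-1}}{(e(g)-1)!}.
\]
If $D(t)=\sum_{i=0}^dD_it^i$, it follows that $\sum_iD_i\,\chi(r-i)=0$ for all $r\in\Z$.

For $r>-d$, the bundle $L^r\otimes K_B^{-1}$ is ample. Kodaira vanishing for orbifolds \cite{MO} then gives $\chi(r)=\dim H^0(B,L^r)$. In particular, $\chi(0)=1$, and $\chi(r)=0$ for $-d<r<0$. For $r\geq1$, the coefficient of $t^r$ in $D(t)\sum_{k\geq0}\chi(k)t^k$ is therefore the full sum $\sum_iD_i\,\chi(r-i)$, which is zero. This proves the first claim.

Formula \eqref{equation: leading} is the leading coefficient of the pole at $t=g$, computed from \eqref{equation: quasi}. For $g\in\mu_m$, the $\lambda_i$ are those of the numbers $g^{-b_j}$ that differ from $1$.
\end{proof}

\begin{lemma}\label{lemma: weights}
We have $D(t)=\prod_{j=0}^{n-1}(1-t^{b_j})$.
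\end{lemma}

\begin{proof}
The number $e(g)$ depends only on the order of $g$, and vanishes if that order exceeds $m$. Hence there are integers $c_1,\dots,c_m$, possibly negative, with
\[
D(t)=\prod_{k=1}^m(1-t^k)^{c_k},\qquad e(g)=\sum_{k:\,g^k=1}c_k .
\]
In particular $\sum_kc_k=n$. For a period $T>0$, equation \eqref{equation: counting} becomes
\begin{equation}\label{equation: global}
\ell(T)=\sum_kc_k\big(1+\#\{h\geq1\mid h/k<T\}\big)=\sum_kc_k\lceil kT\rceil .
\end{equation}
Set $\nu_k=\#\{j\mid b_j=k\}-c_k$, so that
\[
u(t)=\prod_k(1-t^k)^{\nu_k}=\frac{\prod_j(1-t^{b_j})}{D(t)} .
\]
We check the hypotheses of Proposition \ref{proposition: arithmetic}. The second formula in \eqref{equation: local} gives (i). Comparing the first formula in \eqref{equation: local} with \eqref{equation: global} gives (ii). By \eqref{equation: leading},
\[
u(g)=v(g)\prod_{j:\,g^{b_j}=1}b_j\qquad\text{for }g\in\mu_m .
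\]
The right side depends only on the order of $g$, which gives (iii). We conclude that $u=1$.
\end{proof}

\subsection{Proof of Theorems \ref{theorem: polynomial} and \ref{theorem: main}}

\begin{proof}[Proof of Theorem \ref{theorem: polynomial}]
By Lemmas \ref{lemma: Hilbert} and \ref{lemma: weights}, the rings $R$ and $P$ have the same Hilbert series. Lemma \ref{lemma: injective} then shows that $\tau:R_r\to P_r$ is bijective for each $r$. Choose $f_j\in R_{b_j}$ whose expansions \eqref{equation: expansion} have the form
\[
f_0=s+O(s^{-1}),\qquad f_j=Z_j+O(s^{-1})\quad(1\leq j\leq n-1).
\]
Let $\Phi\in P$ be nonzero. The expansion \eqref{equation: expansion} is multiplicative, so $\Phi(f_0,\dots,f_{n-1})$ has the same leading term in $s$ as $\Phi$, and is nonzero. The $f_j$ are thus algebraically independent. They generate a subring with the same Hilbert series as $R$, and this subring must be $R$.
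\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: main}]
We work in the local ring $\cO_{X,o}$, with maximal ideal $\mathfrak m$. Let $I_r=\pi_*\cO_{\cZ}(-rB)$, so that $I_0=\cO_{X,o}$ and $I_1=\mathfrak m$. Consider the exact sequences
\[
0\to\cO_{\cZ}(-(r+1)B)\to\cO_{\cZ}(-rB)\to L^r\to0 .
\]
Since $-B$ is $\pi$-ample, $R^1\pi_*\cO_{\cZ}(-rB)=0$ for large $r$. We saw above that $H^1(B,L^r)=0$ for $r\geq0$. By descending induction, $R^1\pi_*\cO_{\cZ}(-rB)=0$ for all $r\geq0$. It follows that
\[
\bigoplus_{r\geq0}I_r/I_{r+1}\cong R .
\]
Lift the $n$ generators of $R$ from Theorem \ref{theorem: polynomial} to $\mathfrak m$, and let $J$ be the ideal that the lifts generate. Then $\mathfrak m=J+I_r$ for every $r\geq1$. The algebra $\bigoplus_rI_r$ is finitely generated, again because $-B$ is $\pi$-ample, and so $I_r\subset\mathfrak m^2$ for large $r$. Nakayama's lemma gives $\mathfrak m=J$. Thus $\cO_{X,o}$ is regular.

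The last assertion of the theorem follows because a smooth point has minimal log discrepancy $n$.
\end{proof}

\subsection{Dirichlet characters and proof of Proposition \ref{proposition: arithmetic}}\label{subsection: characters}

Like Franz's lemma \cite{Fr}, the proposition rests on Dirichlet's theorem that $L(1,\chi)\neq0$ for every nontrivial Dirichlet character $\chi$, primitive or not.

\begin{proof}[Proof of Proposition \ref{proposition: arithmetic}]
For $g\in\mu_m$, define
\[
\psi(g):=\sum_{k=1}^m\nu_kg^k,\qquad G(g):=\sum_{k:\,g^k\neq1}\nu_k\log(1-g^k),
\]
using the principal branch of the logarithm. The integers $1,\dots,m$ are distinct modulo $m$, so it suffices to show that $\psi=0$.

We first show that $G(g)$ depends only on the order of $g$. Its real part is
\[
\log|u(g)|-\sum_{k:\,g^k=1}\nu_k\log k ,
\]
which has this property by (iii). If $g=e^{2\pi ih/m}$ with $h\geq1$, its imaginary part is
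\[
\pi\sum_{k:\,g^k\neq1}\nu_k\Big(\frac12-\Big\{-\frac{hk}m\Big\}\Big).
\]
Applying (i) to $g$ and to $1$ gives $\sum_{k:\,g^k\neq1}\nu_k=0$. Condition (ii) with $h=m$ gives $\sum_kk\nu_k=0$, and then (ii) in general gives $\sum_k\nu_k\{-hk/m\}=0$. So the imaginary part vanishes.

Next we expand the logarithms. By (i), the terms with $g^k=1$ contribute zero to each $\psi(g^l)$. We obtain the convergent series
\begin{equation}\label{equation: series}
G(g)=-\sum_{l\geq1}\frac{\psi(g^l)}l .
\end{equation}

We now prove that $\psi(g)=0$ by induction on the order $r$ of $g$. For $r=1$ this is (i). Suppose that $r>1$, and that $\psi$ vanishes on elements of smaller order. For $a\in(\Z/r)^\times$, let $\varphi(a)=\psi(g^a)$. By the inductive hypothesis and (i),
\[
\sum_a\varphi(a)=\sum_{g'\in\mu_r}\psi(g')=r\sum_{k:\,r\mid k}\nu_k=0 .
\]
Hence $\varphi=\sum_{\chi\neq1}\varphi_\chi\,\chi$ is a linear combination of nontrivial Dirichlet characters modulo $r$. By \eqref{equation: series} and the inductive hypothesis,
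\[
G(g^a)=-\sum_{\substack{l\geq1\\\gcd(l,r)=1}}\frac{\varphi(al)}l=-\sum_{\chi\neq1}\varphi_\chi\,L(1,\chi)\,\chi(a).
\]
The left side is independent of $a$, so $\varphi_\chi L(1,\chi)=0$ for each $\chi\neq1$. Dirichlet's theorem gives $\varphi=0$, which completes the induction.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{CCLT09}

\bibitem[AGV08]{AGV} D. Abramovich, T. Graber, and A. Vistoli, \emph{Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. 130 (2008), 1337--1398.

\bibitem[AV02]{AV} D. Abramovich and A. Vistoli, \emph{Compactifying the space of stable maps}, J. Amer. Math. Soc. 15 (2002), 27--75.

\bibitem[Am99]{Am} F. Ambro, \emph{On minimal log discrepancies}, Math. Res. Lett. 6 (1999), 573--580.

\bibitem[CT09]{CT} J.-C. Chen and H.-H. Tseng, \emph{Cone theorem via Deligne--Mumford stacks}, Trans. Amer. Math. Soc. 361 (2009), 3549--3558.

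\bibitem[CR02]{CR} W. Chen and Y. Ruan, \emph{Orbifold Gromov--Witten theory}, Orbifolds in mathematics and physics, 25--85, Contemp. Math. 310, Amer. Math. Soc., 2002.

\bibitem[CCLT09]{CCLT} T. Coates, A. Corti, Y.-P. Lee, and H.-H. Tseng, \emph{The quantum orbifold cohomology of weighted projective spaces}, Acta Math. 202 (2009), 139--193.

\bibitem[DN]{DN} L. Digiosia and J. Nelson, \emph{A contact McKay correspondence for links of simple singularities}, arXiv:2107.07102.

\bibitem[EM04]{EM} L. Ein and M. Musta\c{t}\u{a}, \emph{Inversion of adjunction for local complete intersection varieties}, Amer. J. Math. 126 (2004), 1355--1365.

\bibitem[Fr35]{Fr} W. Franz, \emph{\"Uber die Torsion einer \"Uberdeckung}, J. Reine Angew. Math. 173 (1935), 245--254.

\bibitem[Ka79]{Ka} T. Kawasaki, \emph{The Riemann--Roch theorem for complex V-manifolds}, Osaka J. Math. 16 (1979), 151--159.

\bibitem[KO73]{KO} S. Kobayashi and T. Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. 13 (1973), 31--47.

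\bibitem[Ko96]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KM98]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[LZ1]{LZ1} C. Li and Z. Zhou, \emph{K\"ahler compactification of $\C^n$ and Reeb dynamics}, arXiv preprint, 2024.

\bibitem[LZ2]{LZ2} C. Li and Z. Zhou, \emph{Minimal log discrepancy and orbifold curves}, arXiv preprint, 2025.

\bibitem[Ma96]{Ma} D. Markushevich, \emph{Minimal discrepancy for a terminal cDV singularity is 1}, J. Math. Sci. Univ. Tokyo 3 (1996), 445--456.

\bibitem[MO05]{MO} K. Matsuki and M. Olsson, \emph{Kawamata--Viehweg vanishing as Kodaira vanishing for stacks}, Math. Res. Lett. 12 (2005), 207--217.

\bibitem[Mc16]{Mc} M. McLean, \emph{Reeb orbits and the minimal discrepancy of an isolated singularity}, Invent. Math. 204 (2016), 505--594.

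\bibitem[MR23]{MR} M. McLean and A. Ritter, \emph{The McKay correspondence for isolated singularities via Floer theory}, J. Differential Geom. 124 (2023), 113--168.

\bibitem[Mo79]{Mo} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979), 593--606.

\bibitem[NS22]{NS} Y. Nakamura and K. Shibata, \emph{Inversion of adjunction for quotient singularities}, Algebr. Geom. 9 (2022), 214--251.

\bibitem[Sh88]{Sh} V. V. Shokurov, \emph{Problems about Fano varieties}, Birational geometry of algebraic varieties: open problems, Katata, 1988, 30--32.

\bibitem[Vi89]{Vi} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989), 613--670.

\end{thebibliography}
\end{document}
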